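\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cC}{\mathcal{C}}

\title{Jordan's theorem for finite group schemes with selected composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Jordan's theorem on finite linear groups, in the modular form due to Larsen and Pink and in the exponential form due to Robinson, to arbitrary finite group schemes. Let $k$ be an algebraically closed field of characteristic $p$. For a finite group scheme $G$ over $k$, let $t(G)$ be the least index of a trigonalizable subgroup scheme, and let $s(G)$ be the product of the numbers $t(S)$ over the composition factors $S$ of Lie type. Our main result is:

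\hd{Theorem:} \emph{There is an absolute constant $C$ with the following property. Let $p\geq 5$ and $m\geq 4$, and let $G$ be a finite subgroup scheme of $\GL_n$ with no alternating composition factor of degree greater than $m$. Then}
$$s(G)\leq t(G)\leq (Cm)^{n-1}s(G).$$

Apart from the value of $C$, this is best possible. The proof uses the classifications of the finite simple groups and of the simple Lie algebras. Without using either, we also prove a structure theorem of Larsen--Pink type for finite subgroup schemes of $\GL_n$ in every positive characteristic, with bounds depending on $n$ alone.
\end{abstract}

\section{Introduction, notation, and the main results}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A \emph{group} is an affine group scheme of finite type over $k$. Subgroups, stabilizers, centralizers and automorphism groups are understood in the sense of schemes. The \emph{order} of a finite group $G$ is $|G|=\dim k[G]$. Finite groups in the ordinary sense are the \emph{\'etale} ones, and connected finite groups are called \emph{infinitesimal}. We write $G_r$ for the kernel, and $F^rG$ for the image, of the Frobenius homomorphism $F^r:G\to G^{(r)}$.

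A group is \emph{trigonalizable} if all its simple modules have dimension one. For a subgroup of $\GL(V)$, this means that it fixes a flag in $V$ (flags are complete unless we say otherwise). An \'etale group of order prime to $p$ is trigonalizable exactly when it is Abelian. For finite $G$, we set
$$t(G)=\min\{[G:T]: T\leq G,\ T \mbox{ trigonalizable}\}.$$

Suppose that $p\geq 5$. We say that a finite simple group $S$ is \emph{of Lie type} in two cases: when $S$ is an \'etale simple group of Lie type in characteristic $p$, and when $S=H_1/Z(H_1)$ for a simply connected simple algebraic group $H$. In the first case, $t(S)$ lies between $|S|_p$ and the index of a Borel subgroup. In the second, $t(S)=p^{\nu(H)}$, where $\nu(H)$ is the number of positive roots (see Lemma 3.1). We define
$$s(G)=\prod_S t(S),$$
where $S$ runs, with multiplicity, through the composition factors of $G$ of Lie type. We let $m(G)$ be the largest $m\geq5$ for which $\Alt_m$ is a composition factor of $G$, and put $m(G)=4$ if there is none.

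Robinson [22] proved that the finite complex linear groups in any proper section-closed class satisfy Jordan's theorem with an exponential bound. Our first result is the corresponding statement for group schemes.

\hd{Theorem 1.1:} \emph{Let $p\geq5$, and let ${\bf P}$ be a property of finite group schemes over $k$ which passes to subgroups and quotients. Then exactly one of the following holds:}

\smallskip\noindent i) \emph{Every \'etale finite group has property ${\bf P}$.}

\smallskip\noindent ii) \emph{There is a real number $c$ such that $t(G)\leq c^{n-1}s(G)$ for all $n$ and all finite subgroup schemes $G$ of $\GL_n$ with property ${\bf P}$.}

\medskip
This follows from a more precise result, which is the main theorem of the paper.

\hd{Theorem 1.2:} \emph{There is an absolute constant $C$ such that, if $p\geq5$ and $G$ is a finite subgroup scheme of $\GL_n$, then}
$$s(G)\leq t(G)\leq \left(C\,m(G)\right)^{n-1}s(G).$$

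The bound depends neither on $p$ nor on the height of the identity component of $G$. For small $n$, we obtain it from the next theorem, which also covers $p=2$ and $p=3$ and uses no classification of finite simple groups or of simple Lie algebras.

\hd{Theorem 1.3:} \emph{For each $n$ there is a number $J(n)$, independent of $k$ and $p$, such that every finite subgroup scheme $G$ of $\GL_n$ has a subnormal series of length at most $5n^2$, each of whose factors $Q$ is one of the following:}

\smallskip\noindent a) \emph{a group of order at most $J(n)$;}

\smallskip\noindent b) \emph{a trigonalizable group;}

\smallskip\noindent c) \emph{the kernel of an isogeny defined on a semisimple algebraic group $H$ of dimension at most $n^2$;}

\smallskip\noindent d) \emph{a direct product of \'etale simple groups $S_i$ of Lie type in characteristic $p$.}

\smallskip\noindent
\emph{The series may be chosen so that $t(G)\leq J(n)\prod_Q w(Q)$. Here $w(Q)=1$ in cases a) and b), $w(Q)=[Q:Q\cap B]$ for a Borel subgroup $B$ of $H$ in case c), and $w(Q)=\prod_i t(S_i)$ in case d).}

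\medskip
We record some consequences of Theorem 1.2 at once.

\hd{Corollary 1.4:} \emph{Let $p\geq 5$, and let $G$ be a finite subgroup scheme of $\GL_n$.}

\smallskip\noindent i) \emph{If $G$ is infinitesimal, then $t(G)\leq(4C)^{n-1}s(G)$.}

\smallskip\noindent ii) \emph{In all cases, $t(G)\leq e^{O(n)}\,n!\,s(G)$.}

\smallskip\noindent iii) \emph{Every simple $G$-module has dimension at most $(C\,m(G))^{n-1}s(G)$.}

\hd{Proof:} Part i) is immediate, and iii) follows from Lemma 3.1. The group $\Alt_m$ has an elementary Abelian $2$-subgroup of rank $\lfloor m/2\rfloor-1$, while every finite $2$-subgroup of $\GL_n(k)$ can be generated by $3n/2$ elements [12]. Hence $m(G)\leq 3n+3$, which gives ii).

\hd{Corollary 1.5:} \emph{Let $p\geq5$, and let ${\bf Q}$ be a property of finite group schemes which passes to normal subgroups and quotients. Then the conclusion of Theorem 1.1 ii) holds for ${\bf Q}$ if and only if ${\bf Q}$ holds for just finitely many alternating groups.}

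\hd{Proof:} The composition factors of a group with property ${\bf Q}$ have property ${\bf Q}$, so Theorem 1.2 gives one implication. Example 3.2 gives the other.

\medskip
Theorem 1.1 follows from Corollary 1.5, because each \'etale finite group embeds in all sufficiently large alternating groups.

\hd{Remark 1.6:} The questions answered in [22] arose in work of Coulembier, Etingof and Ostrik [9], who bound the dimensions of the simple objects of a semisimple symmetric tensor category in terms of that of a generator. They observe that the groups ${\rm SL}_2(p^r)$ rule out such a bound without semisimplicity. Corollary 1.4 iii) shows that, for representation categories of finite group schemes with $p\geq5$, composition factors of Lie type are the only obstruction.

\section{Earlier work and outline of the proofs}

For \'etale groups, modular versions of Jordan's theorem go back to Brauer and Feit [6]. Larsen and Pink [17] proved the structure theorem which we use in Section 4, and Bajpai and Dona [2] made their proof explicit. Using the classification of the finite simple groups, and continuing work of Weisfeiler, Collins [7, 8] found the optimal bounds: $(n+1)!$ or $(n+2)!$ for large $n$.

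Theorem 1.2 contains the qualitative part of Robinson's theorem for linear groups. Indeed, a finite subgroup of $\GL_n(\mathbb C)$ embeds in $\GL_n(k)$ when $p$ is large, and by the Chermak--Delgado theorem an Abelian subgroup of index $t$ yields a normal one of index at most $t^2$. We do not compute $C$, and we do not improve the constants of [7, 8, 22]. The new content lies in the groups which are not \'etale. For $p=2,3$, where the simple Lie algebras are not classified, we prove only Theorem 1.3.

Three difficulties appear for group schemes. The height is not bounded in terms of $n$, so the Lie algebra does not control the group. A simple module need not remain semisimple on restriction to a normal subgroup. Finally, the subgroup we seek cannot be taken to be normal (Example 3.4).

We prove Theorem 1.3 by descending through algebraic subgroups of bounded degree, a strategy taken from [17]. At each stage, we factor out the largest subgroup of $G$ which is normal in the ambient algebraic group, and then pass to the normalizer of the Lie algebra. A bounded power of Frobenius carries this normalizer into a smooth group.

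For Theorem 1.2, we divide the irreducible groups into cases in the manner of Aschbacher [1]. All but three of the cases give much more than is required. The exceptions are the imprimitive groups, the alternating and symmetric groups, and the groups in which the Frobenius kernel of a classical group on $V$ is normal. In the last case we apply Frobenius and use induction. This step may be repeated arbitrarily often, so it must lose nothing. For that reason, the statement proved by induction concerns self-dual flags.

\medskip
We use the basic theory of group schemes in [10, 13] freely, including the following facts. Twisting by Frobenius is base change along an automorphism of $k$, so it changes none of our invariants. All implied constants are absolute.

\smallskip\noindent (F1) If a finite group $G$ acts on a variety and $y$ is a $k$-point, then $G/\Stab_G(y)$ is a closed subscheme of that variety. Similarly, $[G':G'\cap K]\leq[G:K]$ for subgroups $G',K$ of $G$.

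\smallskip\noindent (F2) If $K\leq G$ and $G/K$ is a finite scheme with one point, then
$$k[G/K]\cong k[y_1,\dots,y_u]/(y_1^{p^{r_1}},\dots,y_u^{p^{r_u}})$$
with all $r_i\geq1$ [10, III, \S3, 6.1]. Thus its dimension is $p^r$ for some $r\geq u$, and $F^rG\leq K^{(r)}$.

\smallskip\noindent (F3) The subgroups of $G_1$ correspond to the restricted subalgebras of $\Lie(G)$. Those normal in $G$ correspond to the $G$-stable subalgebras.

\hd{Lemma 2.1:} \emph{Let a finite group $G$ act on a smooth variety $Y$ of dimension $d$, and let $y\in Y(k)$. Then}
$$[G:\Stab_G(y)]\leq p^{rd}\,[F^rG:\Stab_{F^rG}(y^{(r)})].$$

\hd{Proof:} Let $G'$ be the preimage in $G$ of $\Stab_{F^rG}(y^{(r)})$. The $G'$-orbit of $y$ lies in a fibre of $F^r:Y\to Y^{(r)}$, and that fibre has length at most $p^{rd}$.

\section{Lower bounds and examples}

\hd{Lemma 3.1:} \emph{Let $G$ be finite.}

\smallskip\noindent i) \emph{Every simple $G$-module has dimension at most $t(G)$.}

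\smallskip\noindent ii) \emph{If $N\lhd G$, then $t(G)\geq t(N)t(G/N)$. In particular, $t(G)\geq s(G)$ when $p\geq5$.}

\smallskip\noindent iii) \emph{For $p\geq5$ and $S$ of Lie type, $t(S)$ is as described in Section 1.}

\hd{Proof:} Let $T\leq G$ be trigonalizable. Every simple $G$-module is a quotient of a module induced from a one-dimensional $T$-module, which gives i). For ii), note that $[G:T]=[N:N\cap T]\,[G/N:TN/N]$.

In iii), the upper bounds come from Borel subgroups, and the lower bounds from i) and the Steinberg module. The Steinberg module of $H_1$ is trivial on $Z(H_1)$, since $p$ is odd and so $(p-1)\rho$ lies in the root lattice.

\medskip
We will need the following theorem of Mar\'oti [19, Corollary 1.5]. If $M\geq4$, then an \'etale permutation group $G$ of degree $\ell$ with $m(G)\leq M$ satisfies
\begin{equation}
|G|\leq M!^{\frac{\ell-1}{M-1}}\leq M^{\ell-1}.
\end{equation}

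\hd{Example 3.2:} By (1), solvable subgroups of $\Alt_m$ have order at most $3^{m-1}$. Hence, for $m\geq9$ and $n=jm$, the subgroup $G=(\Alt_m)^j$ of $\GL_n$ has $s(G)=1$ and
$$t(G)\geq (m!/3^m)^j\geq(m/3e)^n.$$
So Theorem 1.2 has the correct dependence on both $m$ and $n$.

\hd{Example 3.3:} The operators $1$, $x$ and $d/dx$ on $k[x]/(x^p)$ span an irreducible nilpotent restricted Lie algebra. Direct powers of the corresponding group are infinitesimal subgroups of $\GL_n$ with $s(G)=1$ and $t(G)\geq p^{\lfloor n/p\rfloor}$. So an exponential factor is needed in Corollary 1.4 i).

\hd{Example 3.4:} Let $p\geq5$, and let $G\leq\GL_p$ be the $r$-th Frobenius kernel of $\Aut(k[x]/(x^p))$. Its order is $p^{r(p-1)+1}$. The stabilizer of the ideal $(x)$ is trigonalizable and has index $p$. However, $\Lie(G)$ is the simple Witt algebra, so every non-trivial normal subgroup of $G$ contains $G_1$. Thus $G$ has no non-trivial solvable normal subgroup, although $s(G)=1$ and $|G|$ is unbounded.

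\section{A bound in arbitrary characteristic}

\hd{Lemma 4.1:} \emph{For each $d$ there is a number $\iota_d$, independent of $k$, with the following property. Let $H$ be a semisimple algebraic group of dimension at most $d$, and let $N$ be the stabilizer in $H$ of a subspace of $\Lie(H)$. Then $N/N^0_{\rm red}$ has length at most $\iota_d$.}

\hd{Proof:} The group $H$ comes from one of finitely many Chevalley group schemes over $\mathbb Z$. So there are $e$ and $\delta$, depending only on $d$, such that $H$ is defined in $\mathbb A^e$ by polynomials of degree at most $\delta$, and the matrix entries of its adjoint representation are given by such polynomials. Then $N$ is also defined by polynomials of degree at most $\delta$.

The components of $N$ have a common codimension $b$ in $\mathbb A^e$. Each has multiplicity equal to the length of $N/N_{\rm red}$, since $N\to N/N_{\rm red}$ is smooth. Take $b$ general linear combinations of the defining polynomials. Every component of $N$ is a proper component of their intersection, and occurs there with at least its multiplicity in $N$. By B\'ezout's theorem [11, \S12.3], the sum of these multiplicities is at most $\delta^e$.

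\hd{Lemma 4.2:} \emph{Let $T$ be a finite \'etale trigonalizable subgroup of a connected reductive group $H$ with Weyl group $W$. Then $[T:T\cap B]\leq|W|$ for some Borel subgroup $B$.}

\hd{Proof:} If $O_p(T)\neq1$, then $T$ lies in a proper parabolic subgroup [5], and we apply induction to the reductive quotient of that subgroup. Otherwise $T$ is Abelian of order prime to $p$, and so normalizes a maximal torus [24, II, 5.16].

\medskip
Theorem 1.3 is the case $H=\GL_n$ of the next result.

\hd{Proposition 4.3:} \emph{For each $d$ there is a number $J_d$, independent of $k$, with the following property. Let $G$ be a finite subgroup of a smooth connected group $H$ of dimension at most $d$. Then $G$ has a subnormal series of length at most $5d$, with factors as in Theorem 1.3 (reading $J_d$ for $J(n)$ and $d$ for $n^2$), and $H$ has a Borel subgroup $B$ with}
$$[G:G\cap B]\leq J_d\prod_Q w(Q).$$

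\hd{Proof:} We use induction on $d$, the case $d=0$ being trivial. The radical of $H$ is trigonalizable and lies in every Borel subgroup. Taking its intersection with $G$ as the first term of the series, we may suppose that $H$ is semisimple.

Let $K$ be the largest subgroup of $G$ which is normal in $H$. It is a factor of type c). If $B$ is a Borel subgroup of $H$ with image $\bar B$ in $H/K$, then $G\cap KB$ is the preimage of $(G/K)\cap\bar B$, and $KB/B$ has length $w(K)$. Hence
$$[G:G\cap B]\leq w(K)\,[G/K:(G/K)\cap\bar B].$$
Passing to $H/K$, we may suppose that $K=1$.

Suppose first that $G$ is \'etale. The group $H$ has a faithful representation whose degree is bounded in terms of $d$. By [17, Theorem 0.2], $G$ has normal subgroups $\Gamma_3\leq\Gamma_2\leq\Gamma_1$ such that $[G:\Gamma_1]$ is bounded in terms of $d$, $\Gamma_1/\Gamma_2$ is of type d), $\Gamma_2/\Gamma_3$ is Abelian of order prime to $p$, and $\Gamma_3$ is a $p$-group. Thus $\Gamma_2$ is trigonalizable, and we have the series. Moreover, $\Gamma_1$ has a solvable subgroup of index $w(\Gamma_1/\Gamma_2)$. By Mal'cev's theorem [29, 3.6], that subgroup has a trigonalizable subgroup of bounded index. Lemma 4.2 now supplies $B$.

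Suppose next that $G$ is not \'etale. Then $G_1\neq1$, so $G_1$ is not normal in $H$. By (F3), the stabilizer $N$ of $\Lie(G)$ is a proper subgroup of $H$, and it contains $G$. As $H$ is smooth and connected, $H'=N^0_{\rm red}$ has smaller dimension than $H$.

Let $p^r$ be the length of $N/N_{\rm red}$. Then $p^r\leq\iota_d$, and $F^rG\leq N_{\rm red}^{(r)}$ by (F2). Let $G'$ be the preimage of $H'^{(r)}$ in $G$. We have $G_r\leq G'\lhd G$, with
$$|G_r|\leq p^{rd}\leq\iota_d^d,\qquad [G:G']\leq\iota_d.$$
Induction, applied to $F^rG'\cong G'/G_r$ in $H'^{(r)}$, gives a series for $G'/G_r$ and a Borel subgroup $B'$ of $H'^{(r)}$. We add the factors $G_r$ and $G/G'$, which are of type a). Choose a Borel subgroup $B$ of $H$ with $B'\leq B^{(r)}$. Lemma 2.1, applied to $G'$ acting on $H/B$, gives
$$[G:G\cap B]\leq\iota_d^{d+1}\,[F^rG':F^rG'\cap B'].$$
This completes the induction. At most five factors were added in the step.

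\hd{Corollary 4.4:} \emph{If $p\geq5$, then $t(G)\leq J(n)s(G)$ for every finite $G\leq\GL_n$.}

\hd{Proof:} It suffices to check that $w(Q)=s(Q)$ in case c). Both quantities are multiplicative under composition of isogenies. Both equal $1$ for a central isogeny, and both equal $p^{\nu(H)}$ for the Frobenius map of a simple group $H$. Since $p\geq5$, any isogeny lifts to the simply connected covers as a product of powers of Frobenius on the simple factors, up to isomorphism.

\section{Invariant subalgebras and infinitesimal coset spaces}

From now on, $p\geq5$. We fix an integer $M\geq4$, and let $\cC$ be the class of finite groups $G$ with $m(G)\leq M$.

\hd{Definition 5.1:} Let $f(n)$ be the least upper bound of $t(G)/s(G)$ over the subgroups $G\in\cC$ of $\GL_n$. It is finite by Corollary 4.4. If $G'\leq G$ are both in $\cC$, the \emph{cost} of $G'$ in $G$ is
$$[G:G']\,s(G')/s(G).$$

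Costs multiply along chains of subgroups. Since $s(G)=s(N)s(G/N)$ for $N\lhd G$, cost is unchanged on taking preimages under a surjection between groups in $\cC$, and the cost of a normal subgroup is at most its index. The least cost of a trigonalizable subgroup is $t(G)/s(G)$.

A finite subgroup of $\PGL_u$ has finite preimage in ${\rm SL}_u$, with the same non-Abelian composition factors. Hence, \emph{if $G\in\cC$ acts linearly or projectively on a space of dimension $u$, faithfully or not, then the stabilizer of some flag lies in $\cC$ and has cost at most $f(u)$.}

\medskip
The next lemma is a form of Clifford theory for group schemes (compare [27]) and of Block's theorem [4]. We include a proof.

\hd{Lemma 5.2:} \emph{Let $V$ be a simple module for a finite group $G$, and let $A$ be a $G$-stable unital subalgebra of $\End(V)$.}

\smallskip\noindent i) \emph{Suppose that $A$ is commutative, and let $K$ be the stabilizer of a maximal ideal $\fm$. Then $A\cong k[G/K]$ and $\dim V=[G:K]\dim(V/\fm V)$.}

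\smallskip\noindent ii) \emph{In general, $A$ is a full matrix algebra over its centre.}

\hd{Proof:} i) If $I$ is a non-zero $G$-stable ideal, then $IV=V$, so $I=A$ by Nakayama's lemma. Hence the orbit $G/K$ is the whole of ${\rm Spec}\,A$. An equivariant coherent sheaf on $G/K$ is locally free of constant rank, which gives the formula for $\dim V$.

ii) Let $W$ be a simple $A$-submodule of $V$, of dimension $w$. The coaction $A\to A\otimes k[G]$ and the action on $W$ give an algebra homomorphism
$$A\to\End(W)\otimes k[G]=M_w(k[G]).$$
Its kernel is a $G$-stable ideal which annihilates $W$. The vectors annihilated by this ideal form a non-zero $G$-submodule of $V$, so the kernel is zero.

The faithful $A$-module $W\otimes k[G]$ is filtered by twists of $W$ by elements of $G(k)$. So every simple $A$-module has dimension $w$. By Wedderburn's principal theorem, $A$ contains a unital copy of $M_w(k)$, and therefore $A=M_w(k)\otimes A'$, where $A'$ is the centralizer of that copy. But the centralizer in $M_w(k[G])$ of any unital copy of $M_w(k)$ is a locally free $k[G]$-algebra of rank one, and so is $k[G]$. Hence $A'$ is commutative.

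\hd{Lemma 5.3:} \emph{Let $G\leq\GL(V)$ be finite, with trigonalizable image in $\PGL(V)$. Then $t(G)\leq\dim V$.}

\hd{Proof:} All composition factors of $V\otimes V^*$ have dimension one. This condition passes to subgroups of $G$ and to subquotients of $V$. We show by induction that it implies that some subgroup $T$ of index at most $\dim V$ has a one-dimensional composition factor $L$ on $V$. This suffices, for then $V\otimes L^*$ is a $T$-subquotient of $V\otimes V^*$, and so $T$ fixes a flag in $V$.

We may suppose that $V$ is simple and $\dim V>1$. Choose $x\in\End(V)$ whose image spans a $G$-stable line in $\End(V)/k$. Then $k[x]$ is a commutative $G$-stable subalgebra other than $k$. Lemma 5.2 i) gives a proper subgroup $K$ and a $K$-quotient of $V$ of dimension $\dim V/[G:K]$, to which induction applies.

\hd{Lemma 5.4:} \emph{Let $G\in\cC$, and let $K$ be a subgroup of index $q$ with $K(k)=G(k)$. Suppose that $K$ acts with unipotent kernel on a space $U$ of dimension $u\geq1$. Then $K$ contains a trigonalizable subgroup whose cost in $G$ is at most $q^{u^2}f(u)$.}

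\hd{Proof:} By (F2), $q=p^r$ and $F^rG\leq K^{(r)}$. So $F^rG$ acts on $U^{(r)}$. Choose a flag $y$ in $U$ such that the stabilizer of $y^{(r)}$ has index at most $f(u)s(G)$ in $F^rG$. The same bound holds in the subgroup $F^rK$, by (F1). Lemma 2.1 gives
$$[G:\Stab_K(y)]\leq q\cdot q^{u(u-1)/2}f(u)s(G).$$
The group $\Stab_K(y)$ has a normal unipotent subgroup with trigonalizable quotient, so it is trigonalizable.

\hd{Corollary 5.5:} \emph{Let $G\in\cC$. Suppose that $O=k[G/K]$ is local of dimension $q>1$, with maximal ideal $\fm$, and let $V$ be a finite-dimensional $G$-equivariant $O$-module. Then for some $u\leq\log_5q$ there is a subgroup $G'\leq K$, of cost at most $q^{u^2}f(u)$ in $G$, such that every subgroup of $G'$ which fixes a flag in $V/\fm V$ fixes a flag in $V$.}

\hd{Proof:} Apply Lemma 5.4 to the images of $G$ and $K$ in $\Aut(O)$, with $U=\fm/\fm^2$, and let $G'$ be the preimage of the resulting subgroup. The bound on $u$ comes from (F2). All $G'$-composition factors of $O$ have dimension one, and $\fm^jV/\fm^{j+1}V$ is a quotient of $(\fm^j/\fm^{j+1})\otimes(V/\fm V)$.

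\section{Bounds for automorphism groups of simple Lie algebras}

By the classification theorem of Block, Wilson, Strade and Premet [21], a finite-dimensional simple Lie algebra $\fs$ over $k$ is classical, of Cartan type, or of Melikyan type. We use the following facts.

\smallskip\noindent (L1) A classical algebra is the quotient of $\Lie(H)$ by its centre, where $H$ is a simply connected simple algebraic group (possibly exceptional). Its universal central extension is $\Lie(H)$ [14]. Its derivation algebra is $\Lie(H_{\rm ad})$ [3], and $H_{\rm ad}(k)$ has index at most $6$ in $\Aut(\fs)(k)$ [25]. So $\Aut(\fs)$ is smooth, with identity component $H_{\rm ad}$.

\smallskip\noindent (L2) An algebra $\fs$ of Cartan or Melikyan type, of dimension $D$, has a natural descending filtration $(\fs_{(i)})$, which is preserved by $\Aut(\fs)(k)$. The algebra $\gr\fs$ lies in degrees between $-3$ and $D$. The last term of its derived series is a graded simple algebra $\mathfrak x$ of Cartan or Melikyan type, with its natural grading, and $\mathfrak x$ has zero centralizer in $\gr\fs$. The subalgebra $\fs_{(0)}$ is proper. Both $\fs/\fs_{(0)}$ and the part of ${\rm Der}(\mathfrak x)$ of negative degree have dimension $O(\log D)$.

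\smallskip
For (L2), see [26, Chapters 4, 6 and 7]. To explain the last assertion, let $n_1,\dots,n_u$ be the divided power parameters of $\mathfrak x$. Then $D\geq p^{\sum n_i}-2$, and the derivations of negative degree are spanned by $\mathfrak x_{<0}$ and the $\partial_i^{p^j}$ with $0<j<n_i$ [26, \S7.1]. They form a space of dimension at most $3+\sum n_i$.

For classical $\fs$ of type $A$, $B$, $C$ or $D$, let $a(\fs)$ be the dimension of the natural module. Then $\dim\fs\geq a(\fs)(a(\fs)-1)/2$. For the exceptional types, put $a(\fs)=248$. In every case, $H_{\rm ad}$ embeds in $\PGL_{a(\fs)}$.

For the other algebras, the group scheme $\Aut(\fs)$ does not preserve the filtration. Such automorphism schemes were studied in detail by Waterhouse [28] and Skryabin [23]. We need only a rough estimate, which can be derived from (L2).

\hd{Lemma 6.1:} \emph{Let $\fs$ be as in (L2), let $G\leq\Aut(\fs)$ be finite, and let $K$ be the stabilizer in $G$ of the natural filtration. Then $[G:K]\leq\exp(O(\log^2D))$.}

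\hd{Proof:} Choose a vector space grading of $\fs$ which splits the filtration. The bracket is then $\mu=\mu_0+\mu_1+\cdots$, where $\mu_i$ raises degree by $i$ and $\mu_0$ is the bracket of $\gr\fs$. Let $P\leq\GL(\fs)$ be the stabilizer of the filtration, and let $U^-$ be the group of maps $u$ such that $u-1$ strictly lowers degree. We grade the polynomial ring $k[U^-]$ by giving weight $i$ to the matrix entries which lower degree by $i$.

Put $E=U^-\cap\Aut(\gr\fs)$. It is defined by the vanishing of the components $(u\cdot\mu_0)_{-j}$ for $0<j\leq3D$. The entries of $(u\cdot\mu_0)_{-j}$ are homogeneous of weight $j$.

\smallskip
We first show that $[G:K]\leq\dim k[E]$. Put $R=k[G]$ and $O=k[G/K]\subseteq R$. As $G/K$ has only one point, it lies in the open cell $U^-$ of $\GL(\fs)/P$. So the universal element of $G(R)$ factors as $u\pi$, with $u\in U^-(O)$ and $\pi\in P(R)$, and the entries of $u$ generate $O$. Let $I_j\subseteq O$ be spanned by the monomials of weight at least $j$ in these entries.

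The bracket $\mu'=\pi\cdot\mu$ has no components of negative degree, and $u\cdot\mu'=\mu$. Modulo $I_1R$ we have $u=1$, so $\mu'_0\equiv\mu_0$. For $j>0$, we therefore obtain
$$0=\sum_{i\geq0}(u\cdot\mu'_i)_{-j}\equiv(u\cdot\mu_0)_{-j}\pmod{I_{j+1}R},$$
since the $i$-th term of the sum has weight $i+j$ in the entries of $u$. Now $I_{j+1}R\cap O=I_{j+1}$, because $R$ is faithfully flat over $O$. Hence the surjection $k[U^-]\to\bigoplus_jI_j/I_{j+1}$ factors through $k[E]$, and so $\dim O\leq\dim k[E]$.

\smallskip
It remains to bound $\dim k[E]$. An element of $E(k)$ acts on $\mathfrak x$, and preserves its natural filtration by (L2). So it acts trivially on $\mathfrak x$, and hence on $\gr\fs$, as $\mathfrak x$ has zero centralizer. Thus $E$ is infinitesimal. Likewise $\Lie(E)$ embeds in the negative part of ${\rm Der}(\mathfrak x)$, so it has dimension $d=O(\log D)$.

By Borel's theorem on connected graded commutative Hopf algebras [20, 7.11],
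$$k[E]\cong k[y_1,\dots,y_d]/(y_1^{p^{r_1}},\dots,y_d^{p^{r_d}}),$$
with each $y_i$ homogeneous of positive weight. The map $k[U^-]\to k[E]$ lifts to a graded surjection onto $k[y_1,\dots,y_d]$. So the ideal $(y_1^{p^{r_1}},\dots,y_d^{p^{r_d}})$ is generated in weights at most $3D$. Hence every $p^{r_i}\leq3D$, and $|E|\leq(3D)^d$.

\hd{Proposition 6.2:} \emph{Let $\fs$ be a simple Lie algebra of dimension $D$, and let $G\in\cC$ be a subgroup of $\Aut(\fs)$.}

\smallskip\noindent i) \emph{If $\fs$ is classical, then $t(G)\leq6f(a(\fs))s(G)$.}

\smallskip\noindent ii) \emph{Otherwise, $t(G)\leq\exp(O(\log^4D))f(u)s(G)$ for some $u=O(\log D)$.}

\hd{Proof:} Part i) follows from (L1). For ii), let $K$ be as in Lemma 6.1, and put $U=\fs/\fs_{(0)}$. Define $K$-stable subspaces by $L_{-1}=\fs$, $L_0=\fs_{(0)}$ and
$$L_{j+1}=\{x\in L_j:[x,\fs]\subseteq L_j\}\qquad(j\geq0).$$
They decrease to zero, since $\fs$ is simple. The bracket embeds $L_j/L_{j+1}$ in ${\rm Hom}(U,L_{j-1}/L_j)$. So the kernel of $K$ on $U$ acts trivially on every $L_j/L_{j+1}$, and is unipotent. Now apply Lemmas 5.4 and 6.1.

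\hd{Lemma 6.3:} \emph{Let $n=\dim V$ be sufficiently large. Let $\fs\subseteq\mathfrak{pgl}(V)$ be a classical simple algebra with $a(\fs)>0.9n$, whose preimage in $\mathfrak{gl}(V)$ is irreducible. Then the derived algebra of that preimage is $\Lie(X)$, where $X$ is ${\rm SL}(V)$, ${\rm Sp}(V)$ or ${\rm SO}(V)$.}

\hd{Proof:} Put $a=a(\fs)$. The group $H$ of (L1) has type $A$, $B$, $C$ or $D$ and large rank. The derived algebra in question is a perfect central extension of $\fs$, and so is a quotient of $\Lie(H)$. Thus $V$ is a simple $\Lie(H)$-module, with some $p$-character $\xi$.

Suppose that $\xi\neq0$. The conjugates of a long root vector span $\Lie(H)$, so $\xi(x)\neq0$ for one such conjugate $x$. As $x^{[p]}=0$, the element $x$ acts invertibly on $V$. It spans the centre of a Heisenberg subalgebra of dimension $2b+1$, where $b$ is $a-2$, $a/2-1$ or $a-4$ in the linear, symplectic and orthogonal cases respectively. Hence $n\geq p^b\geq5^{a/2-1}$, which is false for large $n$.

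So $V$ is restricted. In large rank, every non-trivial restricted simple module other than the natural module and its dual has dimension at least $a(a-1)/2-2$ [18, Theorem 5.1]. This exceeds $n$, and the result follows.

\section{The irreducible case}

\hd{Proposition 7.1:} \emph{There are absolute constants $\kappa$ and $n_1$ with the following property. Let $G\in\cC$ be an irreducible subgroup of $\GL(V)$, where $n=\dim V\geq n_1$, and let $\bar G$ be its image in $\PGL(V)$. Then at least one of the following holds:}

\smallskip\noindent i) \emph{$G$ permutes the summands of a decomposition $V=V_1\oplus\cdots\oplus V_\ell$ into $\ell\geq2$ non-zero subspaces.}

\smallskip\noindent ii) \emph{$\bar G$ is $\Alt_j$ or ${\rm Sym}_j$, with $9\leq j\leq\min(M,n+2)$.}

\smallskip\noindent iii) \emph{$X_1\lhd G$, where $X$ is ${\rm SL}(V)$, ${\rm Sp}(V)$ or ${\rm SO}(V)$.}

\smallskip\noindent iv) \emph{$t(G)\leq\exp(\kappa\log^4n)f(u)f(v)s(G)$ for some positive integers $u,v$ with $u+v\leq0.95n$.}

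\hd{Proof:} Suppose first that $\End(V)$ has a commutative $G$-stable subalgebra $O\neq k$. If $O$ is not local, its primitive idempotents give i). If $O$ is local, then its dimension $q$ satisfies $5\leq q\leq n$, and $\dim(V/\fm V)=n/q$, by Lemma 5.2 i) and (F2). Corollary 5.5 then gives iv), with $u\leq\log_5n$ and $v=n/q$.

We may therefore suppose, by Lemma 5.2 ii), that every $G$-stable subalgebra $A$ of $\End(V)$ is a full matrix algebra over $k$. If $k\neq A\neq\End(V)$, then $\bar G\leq\PGL_u\times\PGL_v$, with $uv=n$ and $u,v\geq2$. A subgroup which fixes a flag in each tensor factor fixes a flag in $V$. So iv) holds, since $u+v\leq n/2+2$.

Thus we may suppose that every non-scalar normal subgroup of $G$ is irreducible. Let $\bar N$ be a minimal normal subgroup of $\bar G$, and let $N$ be its preimage in $\GL(V)$. Then $N$ is irreducible, and $\bar N$ is either \'etale or of height one. Taking commutators gives a homomorphism
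\begin{equation}
C_{\bar G}(\bar N)\to{\rm Hom}(\bar N,\mathbb G_m),
\end{equation}
which has trivial kernel because $N$ is irreducible. We also note that
\begin{equation}
t(G)\leq n\,t(\bar G),\qquad s(G)=s(\bar G),
\end{equation}
by Lemma 5.3. So, to prove iv), it is enough to bound $t(\bar G)$.

\medskip\noindent
\emph{Case 1: $\bar N$ is commutative.} By (2), $\bar N$ is its own centralizer, and the commutator pairing identifies it with its Cartier dual.

We recall why $|\bar N|=n^2$. The functions on $N$ which are homogeneous of degree one form a free $k[\bar N]$-module of rank one. Conjugation by $\bar N$ acts on it through multiplication by characters, so, by self-duality, every subspace stable under conjugation is a $k[\bar N]$-submodule. The matrix coefficients of $V$ span such a subspace, of dimension $n^2$. They have no common zero, so they span the whole module.

If $\bar N$ is \'etale, it is elementary Abelian of rank $a\leq2\log_2n$. Then $|\bar G|\leq n^{2+2a}$, and iv) holds. Otherwise, the span of the $p$-th powers in $\Lie(\bar N)$ is $\bar G$-stable, so $\bar N$ is $\mu_p^a$ or $\alpha_p^a$. Self-duality excludes the former. Thus $\bar N$ is unipotent, and $\bar G/\bar N$ embeds in $\GL_a$, where $a=2\log_pn$. Hence $t(\bar G)\leq f(a)s(\bar G)$, and iv) holds.

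\medskip
In the remaining cases $\bar N$ is perfect, so $C_{\bar G}(\bar N)=1$ by (2). We will twice use the following observation. Suppose that $G$ permutes $j\geq2$ mutually commuting subalgebras $A_i\neq k$ which generate $\End(V)$. Each $A_i$ has zero radical and centre $k$, so $\End(V)=\bigotimes_i A_i$ and $j\leq\log_2n$. A normal subgroup of $G$ of index at most $j!$ then preserves a tensor decomposition of $V$, and iv) follows as above.

\medskip\noindent
\emph{Case 2: $\bar N$ is \'etale and not commutative.} Then $\bar N=S^j$ with $S$ simple. The preimages of the $j$ factors commute, since $S$ is perfect. By the observation, we may suppose that $j=1$. Now $S\leq\bar G\leq\Aut(S)$, and $V$ is an irreducible projective representation of $S$. We use the classification of the finite simple groups.

If $S$ is alternating of degree at least $9$, then that degree is at most $n+2$ [15, 5.3.7], and ii) holds. If $S$ is a smaller alternating group, a sporadic group, or a group of Lie type in characteristic other than $p$, then $|\Aut(S)|\leq n^{O(\log n)}$ by the bounds of Landazuri and Seitz [16], and iv) holds.

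Let $S$ be of Lie type over a field of order $p^e$. Its rank is less than $n$ [15, \S5.4]. By Steinberg's tensor product theorem, $V$ is a product of Frobenius twists of restricted modules, indexed by $\mathbb Z/e$. The set of indices with a non-trivial factor is non-empty, and has at most $\log_2n$ elements. It is stable under translation by the image of $\bar G$ under the field automorphism map ${\rm Out}(S)\to\mathbb Z/e$. So that image has order at most $\log_2n$. The kernel of the map has order $O(n)$. Hence $t(\bar G)\leq O(n\log n)\,t(S)$, and iv) holds.

\medskip\noindent
\emph{Case 3: $\bar N$ has height one and is not commutative.} Put $\fn=\Lie(\bar N)$, and let $\fa$ be a simple $\bar G$-submodule of $\fn$. Then $\fa$ is an ideal of $\fn$. By (F3) and the minimality of $\bar N$, it generates $\fn$ as a restricted Lie algebra. Hence $\fa$ is not Abelian, so it is perfect, and $\bar G$ acts faithfully on it. Since $N$ is generated by $N_1$ and the scalars, the preimage of $\fa$ in $\mathfrak{gl}(V)$ is irreducible.

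Apply Lemma 5.2 to the simple module $\fa$ and the unital algebra $A$ generated by ${\rm ad}\,\fa$. We obtain $A=M_w(O)$ with $O=k[\bar G/K]$, and the bracket of $\fa$ is $O$-bilinear. If $O$ is not local, then $\fa$ is a direct sum of at least two perfect ideals, which are permuted by $G$. Their preimages in $\mathfrak{gl}(V)$ commute, and the observation gives iv).

So let $O$ be local of dimension $q$, and put $\fs=\fa/\fm\fa$. This is a perfect Lie algebra and a module for $M_w(k)$. It is therefore a direct sum of minimal ideals which are isomorphic as $\fs$-modules. Distinct minimal ideals annihilate each other, so if there were two, then $\fs$ would be Abelian. Hence $\fs$ is simple, and
$$q\dim\fs=\dim\fa<n^2.$$

Apply Corollary 5.5 to $\fa$ if $q>1$, and then apply Proposition 6.2 to the image in $\Aut(\fs)$ of the resulting subgroup. We obtain a subgroup of $\bar G$ which fixes a flag in $\fa$, and so is trigonalizable. Its cost is at most $\exp(O(\log^4n))f(u)f(v)$, where $u=O(\log n)$, and $v$ is $a(\fs)$ if $\fs$ is classical and $O(\log n)$ otherwise. So iv) holds unless $\fs$ is classical and $a(\fs)>0.9n$.

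In that situation $q=1$, because $q\geq5$ would give $a(\fs)\leq\sqrt{2/5}\,n+1$ or $a(\fs)=248$. Thus $\fa=\fs$, and Lemma 6.3 applies. The algebra $\Lie(X)$ is $G$-stable, and lies in the derived algebra of $\Lie(G\mathbb G_m)$. That derived algebra lies in $\Lie(G)$, since $G\mathbb G_m/G$ is commutative. By (F3), iii) holds.

\section{Completion of the proof of Theorem 1.2}

By a \emph{form} on $V$ we mean a non-degenerate symmetric or alternating bilinear form. A group \emph{respects} a form if it preserves it up to scalars. A flag $(V_i)$ is \emph{self-dual} if $V_i^\perp=V_{n-i}$ for all $i$, where $n=\dim V$.

\hd{Lemma 8.1:} \emph{Let a finite group $G$ act on $V$, respecting a form.}

\smallskip\noindent i) \emph{If $V$ is an orthogonal sum of $G$-stable lines, then a subgroup of index at most $2^{n-1}$ acts by scalars.}

\smallskip\noindent ii) \emph{If $G$ fixes a flag, then a subgroup of index at most $2^{n-1}$ fixes a self-dual flag.}

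\hd{Proof:} i) The characters $\lambda_1,\dots,\lambda_n$ afforded by the lines all have the same square. We take the intersection of the kernels of the $\lambda_i\lambda_1^{-1}$.

ii) If there is a stable isotropic line $L$, we apply induction to $L^\perp/L$. Otherwise every stable line splits off orthogonally, and i) applies.

\medskip
The lower bound in Theorem 1.2 is Lemma 3.1 ii). The upper bound follows on taking $M=m(G)$ in the next result.

\hd{Proposition 8.2:} \emph{There is an absolute constant $C$ such that the following holds with $c=CM$. If $G\in\cC$ is a subgroup of $\GL(V)$, where $\dim V=n$, then there is a flag $y$ in $V$ with}
$$[G:\Stab_G(y)]\leq c^{n-1}s(G).$$
\emph{If $G$ respects a given form, then $y$ may be chosen self-dual.}

\hd{Proof:} Choose $n_0\geq\max(n_1,5)$ so that $\exp(\kappa\log^4n)\leq2^n$ for all $n\geq n_0$. Choose $C\geq2^{40}$ so that $C\geq2^nJ(n)$ for all $n<n_0$.

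We use induction, first on $n$ and then on $|G|$. The case $n=1$ is trivial, and the cases $2\leq n<n_0$ follow from Corollary 4.4 and Lemma 8.1. So let $n\geq n_0$. By induction, $f(u)\leq c^{u-1}$ for all $u<n$.

\medskip
Suppose first that $V$ has $\ell\geq2$ composition factors. We claim that $y$ may be chosen so that
\begin{equation}
[G:\Stab_G(y)]\leq2^{\ell-1}c^{n-\ell}s(G).
\end{equation}
If no form is given, we pass successively to the stabilizer of a flag in each composition factor. The total cost is at most $c^{n-\ell}$.

If a form is given, let $W$ be a maximal totally isotropic submodule. Then $W^\perp/W$ is an orthogonal sum of non-degenerate simple modules $U_1,\dots,U_j$, where $j\leq\ell$. We pass successively to the stabilizer of a flag in each composition factor of $W$, and of a self-dual flag in each $U_i$. All these modules have dimension less than $n$, so the total cost is again at most $c^{n-\ell}$.

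The resulting subgroup is trigonalizable. It fixes a flag in a totally isotropic subspace $W'$ such that $W'^\perp/W'$ is an orthogonal sum of at most $j$ stable lines, one for each $U_i$ of odd dimension. Lemma 8.1 i) now gives (4).

\medskip
Suppose now that $V$ is irreducible. We consider the four cases of Proposition 7.1.

In case i), let $G'$ be the kernel of the action on the $\ell$ summands. By (1), $[G:G']\leq M^{\ell-1}$. The group $G'$ has at least $\ell$ composition factors on $V$, and $s(G')\leq s(G)$. So (4) gives a flag, self-dual if required, whose stabilizer has index at most
$$(2M)^{\ell-1}c^{n-\ell}s(G)\leq c^{n-1}s(G).$$

In case ii), the scalars in $G$ fix every flag. They have index at most
$$j!\leq(n+2)^3M^{n-1}\leq c^{n-1}.$$

In case iv), Lemma 8.1 ii) gives a flag, self-dual if required, whose stabilizer has index at most
$$2^{n-1}\,2^n\,c^{0.95n-2}s(G).$$
This is at most $c^{n-1}s(G)$, since $c^{0.05}\geq4$.

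It remains to treat case iii). If $X$ is symplectic or orthogonal, then its form is the only $X_1$-invariant bilinear form on $V$, up to scalars. So $G$ respects it. Conversely, any form respected by $G$ is $X_1$-invariant, because $X_1$ has no non-trivial characters. So, if a form is given, then $X\neq{\rm SL}(V)$ and the form is that of $X$.

Let $Y$ be the variety of all flags if $X={\rm SL}(V)$, and the variety of self-dual flags otherwise. Then $G$ acts on $Y$, which is smooth of dimension $\nu(X)$. The group $F^1G\cong G/G_1$ lies in $\cC$ and has smaller order than $G$. It acts faithfully on $V^{(1)}$, and respects the twist of the form of $X$ when there is one. By induction, there is $y\in Y(k)$ such that the stabilizer of $y^{(1)}$ has index at most $c^{n-1}s(G/G_1)$ in $F^1G$.

Since $X_1\lhd G_1$, we have $s(G_1)\geq s(X_1)=p^{\nu(X)}$. Lemma 2.1 therefore gives
$$[G:\Stab_G(y)]\leq p^{\nu(X)}c^{n-1}s(G/G_1)\leq c^{n-1}s(G).$$
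This completes the proof of the proposition, and of Theorem 1.2.

\section{References}

\noindent [1] Aschbacher, M., \emph{On the maximal subgroups of the finite classical groups}, Invent. Math., 76, (1984), 469--514.

\smallskip\noindent [2] Bajpai, J. and Dona, D., \emph{A CFSG-free explicit Jordan's theorem over arbitrary fields}, arXiv:2411.11632.

\smallskip\noindent [3] Block, R.E., \emph{Trace forms on Lie algebras}, Canad. J. Math., 14, (1962), 553--564.

\smallskip\noindent [4] Block, R.E., \emph{Determination of the differentiably simple rings with a minimal ideal}, Ann. of Math., 90, (1969), 433--459.

\smallskip\noindent [5] Borel, A. and Tits, J., \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math., 12, (1971), 95--104.

\smallskip\noindent [6] Brauer, R. and Feit, W., \emph{An analogue of Jordan's theorem in characteristic $p$}, Ann. of Math., 84, (1966), 119--131.

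\smallskip\noindent [7] Collins, M.J., \emph{On Jordan's theorem for complex linear groups}, J. Group Theory, 10, (2007), 411--423.

\smallskip\noindent [8] Collins, M.J., \emph{Modular analogues of Jordan's theorem for finite linear groups}, J. Reine Angew. Math., 624, (2008), 143--171.

\smallskip\noindent [9] Coulembier, K., Etingof, P. and Ostrik, V., \emph{Asymptotic properties of tensor powers in symmetric tensor categories}, arXiv:2301.09804.

\smallskip\noindent [10] Demazure, M. and Gabriel, P., \emph{Groupes alg\'ebriques I}, Masson, Paris, (1970).

\smallskip\noindent [11] Fulton, W., \emph{Intersection Theory}, Springer, Berlin, (1984).

\smallskip\noindent [12] Isaacs, I.M., \emph{The number of generators of a linear $p$-group}, Canad. J. Math., 24, (1972), 851--858.

\smallskip\noindent [13] Jantzen, J.C., \emph{Representations of Algebraic Groups}, second edition, Amer. Math. Soc., Providence, (2003).

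\smallskip\noindent [14] van der Kallen, W., \emph{Infinitesimally Central Extensions of Chevalley Groups}, Lecture Notes in Math., 356, Springer, (1973).

\smallskip\noindent [15] Kleidman, P. and Liebeck, M., \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge University Press, (1990).

\smallskip\noindent [16] Landazuri, V. and Seitz, G.M., \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra, 32, (1974), 418--443.

\smallskip\noindent [17] Larsen, M.J. and Pink, R., \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc., 24, (2011), 1105--1158.

\smallskip\noindent [18] L\"ubeck, F., \emph{Small degree representations of finite Chevalley groups in defining characteristic}, LMS J. Comput. Math., 4, (2001), 135--169.

\smallskip\noindent [19] Mar\'oti, A., \emph{On the orders of primitive groups}, J. Algebra, 258, (2002), 631--640.

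\smallskip\noindent [20] Milnor, J.W. and Moore, J.C., \emph{On the structure of Hopf algebras}, Ann. of Math., 81, (1965), 211--264.

\smallskip\noindent [21] Premet, A. and Strade, H., \emph{Simple Lie algebras of small characteristic VI. Completion of the classification}, J. Algebra, 320, (2008), 3559--3604.

\smallskip\noindent [22] Robinson, G.R., \emph{Bounding the order of complex linear groups and permutation groups with selected composition factors}, arXiv:2303.06011.

\smallskip\noindent [23] Skryabin, S., \emph{Modular Lie algebras of Cartan type over algebraically non-closed fields II}, Comm. Algebra, 23, (1995), 1403--1453.

\smallskip\noindent [24] Springer, T.A. and Steinberg, R., \emph{Conjugacy classes}, in Lecture Notes in Math., 131, Springer, (1970), 167--266.

\smallskip\noindent [25] Steinberg, R., \emph{Automorphisms of classical Lie algebras}, Pacific J. Math., 11, (1961), 1119--1129.

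\smallskip\noindent [26] Strade, H., \emph{Simple Lie Algebras over Fields of Positive Characteristic I: Structure Theory}, de Gruyter, Berlin, (2004).

\smallskip\noindent [27] Voigt, D., \emph{Induzierte Darstellungen in der Theorie der endlichen, algebraischen Gruppen}, Lecture Notes in Math., 592, Springer, (1977).

\smallskip\noindent [28] Waterhouse, W.C., \emph{Automorphism schemes and forms of Witt Lie algebras}, J. Algebra, 17, (1971), 34--40.

\smallskip\noindent [29] Wehrfritz, B.A.F., \emph{Infinite Linear Groups}, Springer, Berlin, (1973).

\end{document}
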